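# Breaking the Sorting Barrier for Minimum-Cost Arborescences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic comparison–addition algorithm that finds a minimum-cost arborescence (directed minimum spanning tree) in $O(m\sqrt{\log n}\,(\log\log n)^{1/4})$ time for arbitrary real costs. A second version runs in $o(n\log n)$ time whenever $m=o(n\log n/\log\log n)$. The best previous bound in this model was $O(m+n\log n)$, due to Gabow, Galil, Spencer and Tarjan (1986). We keep arcs in packets, which resemble those of Gabow's data structure for weighted matching, and turn the packets into nodes of a shortest-path instance.

## 1. Introduction

Let $G$ be a digraph with $n$ vertices, $m\ge n$ arcs and real arc costs $w$. An *$r$-arborescence* consists of one arc leaving each vertex other than $r$, chosen so that every vertex reaches $r$. (Reverse all arcs to get the other common convention.) Write $\mathrm{opt}_G(r)$ for the minimum cost of an $r$-arborescence.

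We use the comparison–addition model. Costs can only be added and compared, and all other computation uses $O(\log n)$-bit words.

**Previous results.** Chu and Liu [CL65], Edmonds [E67] and Bock [B71] solved the problem by contracting cycles. Tarjan [T77] implemented their algorithm in $O(m\log n)$ time. Gabow, Galil, Spencer and Tarjan [GGST86] achieved $O(m+n\log n)$, and observed that determining the order of Edmonds' contractions is as hard as sorting.

To our knowledge their bound has not been improved for real costs. It is described as likely optimal in [BKW23] and is the bound quoted in [DK26]. For integer costs on a word RAM, $O(m\log\log n)$ is known [MTTZ06], but that method does not apply in our model.

For directed single-source shortest paths (SSSP), the sorting barrier was broken in [DMMSY25]. The bound was improved to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ in [DMSY26], and to $O(n\sqrt{\log n}(\log\log n)^{1/4})$ for $m=O(n)$ in [GZ26]. The known reduction from arborescences to SSSP [L85, FO19] uses a logarithmic number of full SSSP computations, so it gains nothing from these results.

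**Theorem 1.** A minimum-cost arborescence can be found deterministically in the comparison–addition model within each of the following time bounds:

**(a)** $O\big(m\sqrt{\log n}\,(\log\log n)^{1/4}\big)$;

**(b)** $O\big(\sqrt{mn\log n\log\log n}+\min\{m\sqrt{\log n},\ m^{1/3}(n\log n)^{2/3}\}\big)$, provided $m\le n\log n/\log\log n$.

In the same time the algorithm computes $\mathrm{opt}_G(r)$ for all roots $r$. It can then output an optimal arborescence for any root in $O(n)$ time.

Bound (b) is $o(n\log n)$ for all $m=o(n\log n/\log\log n)$. The old bound is already linear for $m\ge n\log n$, so only a $\log\log n$ window of densities is left unimproved. The theorem also covers optimum branchings, by adding an artificial root.

For $m=O(n)$, bound (a) equals the best known bound for directed shortest paths, and any improvement would improve that bound too. Indeed, given nonnegative lengths, add a cost-0 arc from every vertex to $s$. Then $\mathrm{opt}(r)$ is the distance from $s$ to $r$ (compare [FO19]).

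**Method and credit.** Gabow [G16] showed that a search in Edmonds' *matching* algorithm can be done within the time bound of Dijkstra's algorithm. His obstacle was that contraction makes many edges useless, and deleting them one by one from a priority queue is too slow. He keeps each blossom's edges in *packets* and a *loose list*. Packets move unopened when blossoms merge, and the remaining work is paid for by increases in *rank*, the logarithm of size.

Section 3 uses Gabow's terms for a similar scheme in Edmonds' other contraction algorithm. Our packets become nodes of an implicit graph, whose search touches little more than what is about to be contracted. All the searches together then have the size of one shortest-path computation. Gabow's nearest-common-ancestor structure is not needed. We also borrow:

- contraction of shortest-path balls from Lovász [L85];
- smallest-first processing with leftist heaps from Cheriton and Tarjan [CT76];
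- heaps with several items per node from Pinotti and Pucci [PP91];
- the treatment of a heap as a graph from Eppstein [Ep98].

The searches must take time proportional to their output, in implicit graphs of unbounded in-degree. The published SSSP theorems first reduce the degrees of the whole graph, so we cannot quote them. Sections 4 and 5 prove the version we need.

The recursion and grouping there follow [DMMSY25, DMSY26]. For (a), nested searches come from [C26] and the "B1" draft cited in [GZ26], and walk tables come from [GZ26]. For (b), we credit the sorted, pruned adjacency lists and the term $m^{1/3}(n\log n)^{2/3}$ to the publicly posted "C-HD" SSSP algorithm (see [GZ26] for references).

## 2. Preliminaries

Logarithms are binary, and $n$ exceeds a suitable constant. We simulate subtraction by storing $a-b$ as the pair $(a,b)$.

Remove loops and all but a cheapest copy of each parallel arc, so $\log m=O(\log n)$. Subtract the least cost from all costs, which shifts the cost of every arborescence equally. Add a Hamiltonian cycle whose arcs each cost more than all original arcs together. An optimum uses one of these arcs only if the original instance is infeasible for that root. We may therefore assume that **$G$ is strongly connected and $w\ge0$**.

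We use linear-time selection, Fibonacci heaps [FT87], and three further facts.

- **(F1)** Any $j$ nonempty leftist heaps with $q$ nodes in total can be melded in $O(j(1+\log(q/j)))$ steps. A subtree of a leftist heap is a leftist heap [T83, Ch. 3].
- **(F2)** The $j$ smallest items in a heap-ordered binary tree can be found in $O(j)$ time [F93].
- **(F3)** On $n$ elements, any sequence of unions and $q$ finds takes $O(q+n\log\log n)$ time [T83, Ch. 2].

**Labels.** Let $H$ be a digraph with nonnegative lengths $\ell$ and integer identifiers for its nodes and arcs. A *label at $v$* is a tuple $(x,h,v,e)$ recording a length, a number of arcs, the end node and the last arc. Labels are ordered lexicographically. For an arc $f=vv'$ put
$$(x,h,v,e)\oplus f=(x+\ell(f),\,h+1,\,v',\,f).$$
Then $\sigma\oplus f>\sigma$. Also, $\sigma\le\sigma'$ implies $\sigma\oplus f\le\sigma'\oplus f$ for labels at the same node.

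For a set $S$ of labels, let $\lambda_S(v)$ be the least label at $v$ obtained by extending a member of $S$ along a walk, or $\infty$ if there is none. A finite $\lambda_S(v)$ either lies in $S$ or equals $\lambda_S(u)\oplus e$, where $e=uv$ is its last arc.

**Prefix search.** Suppose $H$ has node identifiers in $[1..N]$ and out-degree at most $\Delta$. It is given by a routine that lists the arcs leaving a node in $O(\Delta)$ time. Given a source $s$ and a target $\bot$, order the reachable nodes by $\lambda_\sigma$, where $\sigma=(0,0,s,\mathrm{nil})$.

A *prefix search* returns the set $Z$ of nodes up to and including $\bot$, **unsorted**, with their labels. If $\bot$ is unreachable, it returns all reachable nodes. The last arcs form a shortest-path tree on $Z$, and no node outside $Z$ is closer to $s$ than a node of $Z$.

Scratch arrays are allocated once. After each use, only the entries that were touched are cleared.

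## 3. From arborescences to prefix searches

**Theorem 2.** Let $\delta$ be an integer with $1\le\delta\le\lceil m/n\rceil$. Suppose prefix searches with $\Delta=\delta+2$ and $N=O(m)$ take $O(g|Z|)$ time. Then all the tasks of Theorem 1 can be done in $O(gm/\delta+m\log\log n)$ time.

### 3.1 Contracting a ball

**Lemma 3.** Let $G$ be strongly connected with $w\ge0$. Let $Y$ be a vertex set, $s\in Y$ and $D\ge 0$. Let $d(v)$ be the distance from $s$ to $v$ in $G[Y]$. Assume:

1. every $v\in Y\setminus\{s\}$ has a cost-0 arc $\tau(v)$ into $Y$, and following these arcs leads to $s$;
2. $d(v)\le D$ for all $v\in Y$;
3. $d(u)+w(e)\ge D$ for every arc $e=uv$ leaving $Y$.

Form $G'$ by contracting $Y$ and giving each arc $e=uv$ leaving $Y$ the cost $w(e)+d(u)-D\ge0$. Then
$$\mathrm{opt}_G(r)=\begin{cases}\mathrm{opt}_{G'}(r)+D&\text{if }r\notin Y,\\ \mathrm{opt}_{G'}(Y)+d(r)&\text{if }r\in Y.\end{cases}$$

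*Proof.* For $x\in Y$, let $A_x$ consist of a shortest simple $s$–$x$ path in $G[Y]$ and the arcs $\tau(v)$ for all $v\in Y$ off this path. It is an $x$-arborescence of $G[Y]$ of cost $d(x)$.

Take an optimal arborescence of $G'$. If $r\in Y$, add $A_r$. Otherwise add $A_u$, where $u$ is the tail of its arc leaving $Y$. This proves "$\le$".

For "$\ge$", we claim that on any simple path from $s$ to a vertex $x\in Y$, the arcs with tails in $Y$ cost at least $d(x)$. This is clear if the path stays in $Y$. Otherwise, its part up to and including the first arc leaving $Y$ costs at least $D\ge d(x)$.

Let $A$ be an $r$-arborescence of $G$, and let $A_0$ be its arcs with tails outside $Y$.

If $r\in Y$, then $A_0$ is a $Y$-arborescence of $G'$. The claim, applied to the $s$–$r$ path of $A$, gives $w(A)\ge w(A_0)+d(r)$.

If $r\notin Y$, let $e=uv$ be the last arc with tail in $Y$ on the $s$–$r$ path of $A$. Then $A_0+e$ is an $r$-arborescence of $G'$, of cost $w(A_0)+w(e)+d(u)-D$. The claim, applied to the $s$–$u$ subpath, gives $w(A)\ge w(A_0)+w(e)+d(u)$. ∎

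We call the vertices of the current contracted graph *blossoms*. The algorithm maintains a rooted spanning forest on them. Each nonroot blossom $X$ has an arc $\tau(X)$ of current cost 0 to its parent. Initially every vertex is a tree by itself.

The *volume* $\mathrm{vol}(T)\ge1$ of a tree $T$ is the number of arcs of the uncontracted graph with tails in $T$. Its *rank* is $\lfloor\log \mathrm{vol}(T)\rfloor$. Two union–find structures give the blossom and the tree containing each vertex.

### 3.2 Packets

Each blossom $X$ stores a set of arcs with tails in $X$. This set includes all arcs leaving $X$ and possibly some internal arcs. Each stored arc has a nonnegative *key*, which is its current cost if it leaves $X$.

Fewer than $\delta$ of these arcs are in a *loose list*. The others are in *packets* of exactly $\delta$ arcs. The packets are the nodes of a leftist heap in which **every key of a packet is at most every key of its children**.

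Let $\mu(P)$ be the least key of packet $P$. We store $\mu$ explicitly only at the root. Otherwise we store differences: $\mathrm{key}(e)-\mu(P)$ for $e\in P$, and $\mu(P')-\mu(P)$ for each child $P'$. A constant can therefore be added to a whole heap in $O(1)$ time.

Melding is done as in ordinary leftist heaps, except for the comparison of two roots $P,P'$. Suppose the largest key of $P$ is at most that of $P'$. By selection, give the $\delta$ smallest of their $2\delta$ arcs to $P$ and the rest to $P'$. Neither packet's maximum increases, so both heaps remain ordered, and $P$ can now be placed above all other packets of both heaps. Thus (F1) holds with $O(\delta)$ time per step. In particular, the initial heaps can be built in $O(m)$ time.

For a tree $T$, define the *search graph* $H_T$. Its nodes are the blossoms of $T$, their packets, and a target $\bot$. For a stored arc $e$, let $\mathrm{end}(e)$ be the blossom containing its head if that blossom is in $T$, and $\bot$ otherwise. The arcs of $H_T$ are:

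| Arc | Length |
|---|---|
| $X\to\mathrm{end}(e)$, for each loose arc $e$ of $X$ | $\mathrm{key}(e)$ |
| $X\to P$, for the root packet $P$ of $X$ | $\mu(P)$ |
| $P\to\mathrm{end}(e)$, for each $e\in P$ | $\mathrm{key}(e)-\mu(P)$ |
| $P\to P'$, for each child $P'$ of $P$ | $\mu(P')-\mu(P)$ |

Lengths are nonnegative and out-degrees are at most $\delta+2$. We give packets larger identifiers than blossoms and $\bot$.

The graph $H_T$ is never built. Listing a node's arcs takes $O(\delta)$ steps and finds. By (F3) we may count each find as $O(1)$, at an additive total cost of $O(n\log\log n)$.

Lengths telescope: the route from $X$ to $\mathrm{end}(e)$ that represents $e$ has length $\mathrm{key}(e)$. So distances between blossoms in $H_T$ equal those in the subgraph of the current graph induced by $T$.

### 3.3 One round

Choose a tree $T$ of minimum rank, with root $s$. Run a prefix search from $s$ in $H_T$, obtaining $Z$. Let $d$ denote distance from $s$ in $H_T$, and let $D$ be the largest distance in $Z$. Let $Y$ consist of the blossoms in $Z$ and all their ancestors in $T$. We find $Y$ by following parents until we meet a blossom already included.

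By strong connectivity there are two cases. If $T$ is the only tree, then $Y$ contains every blossom. Otherwise $\bot\in Z$ and $D=d(\bot)$.

We check the hypotheses of Lemma 3.

1. $Y$ is closed under parents, which gives condition 1.
2. A blossom of $Z$ has distance at most $D$ and a shortest path inside $Z$. Now let $X'\notin Z$ be an ancestor of $X\in Z$. Then $D\le d(X')\le d(X)\le D$. So a shortest path to $X$, followed by $\tau$-arcs, is a shortest path to $X'$. Thus $d$ agrees on $Y$ with distance inside $Y$, and condition 2 holds.
3. If $e$ leaves $Y$ from $X$, then $\mathrm{end}(e)$ is $\bot$ or lies outside $Z$. Hence $d(X)+\mathrm{key}(e)\ge D$.

Contract $Y$ into a new blossom, even if $|Y|=1$. Record its members, their distances and $\tau$-arcs, a shortest-path tree on them, and $D$.

If $T$ was the only tree, stop. Otherwise, the stored arc through which the search reached $\bot$ now has cost 0. Make it $\tau(Y)$, which attaches $T$ to another tree. There are thus exactly $n$ rounds.

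The new blossom's arcs are assembled as follows.

1. For each $X\in Y$, add $d(X)-D$ to all its keys.
2. *Open* the loose lists of these blossoms and all packets in $Z$. Discard the opened arcs whose heads are in $Y$.
3. Cut the other opened arcs into new packets and one loose list.
4. Meld the new packets with the unopened subtrees of the old heaps.

The last step is valid because a packet's only incoming arc comes from its parent or its blossom. The opened packets therefore form a top part of each heap.

Keys remain nonnegative. For retained opened arcs this is condition 3. For an unopened packet $P$ of $X$ it follows from $d(X)+\mu(P)=d(P)\ge D$.

### 3.4 Proof of Theorem 2

For a round, put $z=|Z|+|Y|$.

**Lemma 4.** Summed over all rounds, $\sum z=O(m/\delta)$ and $\sum\mathrm{vol}(T)=O(m\log n)$.

*Proof.* There are $2n$ blossoms in the whole execution, and each is contracted at most once. So $\sum|Y|\le2n$.

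Call a packet $P\in Z$ *exhausted* if it has a child $P'\in Z$. Let $e\in P$. The arc $P\to\mathrm{end}(e)$ is no longer than $P\to P'$, which is the only arc into $P'$. Both arcs add one hop to the label of $P$, and $\mathrm{end}(e)$ has the smaller identifier. So $\mathrm{end}(e)$ strictly precedes $P'$ in the search order. It therefore lies in $Z$ and is not $\bot$, and $e$ is discarded.

Hence at most $m/\delta$ packets are ever exhausted. Every packet in $Z$ is either the root packet of a blossom of $Y$ or a child of an exhausted packet. This gives $\sum z=O(n+m/\delta)=O(m/\delta)$.

In each round but the last, $T$ joins a tree of at least the same rank, so the rank increases. Each arc is therefore counted in $\mathrm{vol}(T)$ in $O(\log n)$ rounds. ∎

The searches take $O(gm/\delta)$ time in total. Keeping trees in buckets by rank, the rest of a round takes $O(\delta z)$ amortized time apart from melding.

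A round melds $j\le2z$ heaps with at most $\mathrm{vol}(T)/\delta$ packets in total. By (F1) and the inequality $\log x\le\log\log n+x/\log n$, this takes time
$$O\Big(\delta j\Big(1+\log\frac{\mathrm{vol}(T)}{\delta j}\Big)\Big)=O\Big(\delta z\log\log n+\frac{\mathrm{vol}(T)}{\log n}\Big).$$
By Lemma 4 the total is $O(m\log\log n)$.

It remains to produce the output. By Lemma 3, $\mathrm{opt}_G(r)$ is a sum with one term per round. The term is $d(X)$ if $r$ lies in a member $X$ of $Y$, and $D$ otherwise. Start from $\sum D$ and accumulate the corrections $d(X)-D$ down the blossom hierarchy. This gives all $n$ values in $O(n)$ time.

To construct an $r$-arborescence, *expand* the pair (final blossom, $r$). To expand $(Y,x)$, let $X$ be the member of $Y$ containing $x$, and output the set $A_X$ of Lemma 3. Then expand $(X,x)$. For each other member $X'$, expand $(X',x')$, where $x'$ is the tail of the arc just chosen for $X'$. Original vertices need no expansion.

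One walk up the hierarchy from $x$ to $Y$ identifies the members needed for the whole chain of expansions with that $x$. These walks share no hierarchy edges, so the time is $O(n)$. The result is optimal by Lemma 3. ∎

## 4. Prefix search without sorting

Fix positive integers $L\ge2$, $k$ and $c$, and put $t=kc$. Assume
$$\Delta\le L,\qquad k\le L,\qquad c\ge\log\Delta,\qquad t\ge6\log L.\tag{1}$$

When a node's arcs are first needed, we *load* it. This means sorting its arcs into an array by (length, head, identifier) and keeping only the first arc to each head. Loading changes no value of $\lambda$ and takes $O(\Delta t)$ time.

### 4.1 The recursion

The procedure $\mathrm{Search}(S,B,K)$ marks nodes and assigns labels $\mathrm{val}(v)$ to them. The *budget* $K\le2^L$ is a power of two. The bound $B$ is a label or $\infty$. The *sources* $S$ are labels below $B$ at distinct unmarked nodes. We require
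$$|S|\le K,\qquad\text{and}\qquad |S|\le LK/2^t\ \text{ if }K>2^{2t}.\tag{2}$$

Let $H_0$ be the subgraph induced by the nodes unmarked on entry. Within a call, $\lambda$ refers to $H_0$.

**Specification.** The call returns a bound $B'\le B$ and the set
$$U=\{v\in H_0:\lambda_S(v)<B'\}.$$
It marks exactly $U$ and sets $\mathrm{val}=\lambda_S$ on $U$. Moreover $|U|\le2K$. Either $B'=B$, and the call is *full*, or $B'<B$ and $|U|\ge K$, and the call is *partial*.

A *run* is a top-level call with one source and no nodes marked.

**Base case, $K\le2^{2t}$.** Run Dijkstra's algorithm from $S$ in $H_0$ with a binary heap. Stop when $K$ nodes are settled or no unsettled node has a tentative label below $B$. Return the settled nodes. Let $B'$ be the minimum of $B$ and the tentative labels of unsettled nodes.

For $K>2^{2t}$ there are four steps.

**Step 1: local searches.** We grow a forest $\Phi$ of arcs of $H_0$, ignoring their directions. It starts empty. Take each $\sigma\in S$ in turn. If its node is already in $\Phi$, *keep* $\sigma$.

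Otherwise perform a *local search*, implemented in Section 5. It returns a tree $R$ of at most $k$ nodes that contains the node of $\sigma$ and satisfies $\lambda_\sigma(v)<B$ for all $v\in R$. It reports one of two outcomes.

- $R$ has exactly one node in $\Phi$, or it has $k$ nodes and none in $\Phi$. Add $R$ to $\Phi$ and *keep* $\sigma$.
- $R$ contains every $v$ with $\lambda_\sigma(v)<B$, and these labels have been computed. Save them and *retire* $\sigma$.

Let $S^*$ be the set of kept sources. Every component of $\Phi$ has at least $k$ nodes.

**Step 2: groups.** Cut an Euler tour of each component of $\Phi$ into *segments* of at most $k$ node occurrences. A component with $x\ge k$ nodes needs $\lceil(2x-1)/k\rceil\le3x/k$ segments. Assign each kept source to one segment containing its node. The sources assigned to a segment form a *tour group*.

We also use *arc groups*. The arc group of a marked node $u$ is a suffix of its sorted array, representing the labels $\mathrm{val}(u)\oplus e$. Every group has at most $L$ labels. Its *key* is its least label.

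Put the nonempty tour groups in a leftist heap $Q$.

**Step 3: batches.** Set $U=\emptyset$ and $M=K/2^{2t}$. While $Q\ne\emptyset$ and $|U|<K$, perform iteration $i=1,2,\dots$ as follows.

1. If $|Q|>M$, let $B_i$ be the $(M+1)$-st smallest key. Otherwise let $B_i=B$. Remove from $Q$ all groups with keys below $B_i$.
2. From their labels below $B_i$, take the least one at each unmarked node. Call this set $S_i$.
3. Compute $(B_i',U_i)=\mathrm{Search}(S_i,B_i,K/2^t)$, and add $U_i$ to $U$.
4. Delete all labels below $B_i'$ from the removed groups. From removed tour groups, also delete all labels at marked nodes.
5. For each $u\in U_i$, use binary search to form the arc group of its labels $\mathrm{val}(u)\oplus e\ge B_i'$.
6. Put into $Q$ all removed or new groups that are nonempty and have key below $B$.

If $Q$ ends empty, set $B'=B$. Otherwise let $B'$ be the last $B_i'$. Discard $Q$.

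**Step 4: retired sources.** Consider each saved label below $B'$, say at $v$. If $v$ is unmarked, mark it, add it to $U$ and give it this label. Otherwise replace $\mathrm{val}(v)$ by this label if it is smaller. Return $(B',U)$.

### 4.2 Correctness

**Lemma 5.** Every call in a run meets the specification.

*Proof.* Apart from the run's initial source, the last arc of every source has a tail that was marked before the call began. Arc groups belong to nodes marked during the call. So the labels in $Q$ have distinct last arcs, and keys are distinct. An iteration therefore removes exactly $\min(M,|Q|)$ groups. Hence $|S_i|\le LM$, which gives (2) for the subcall.

We use induction on $K$. The base case is Dijkstra's algorithm.

Write $\lambda^*=\lambda_{S^*}$. A *candidate* is a member of $S^*$ or a label $\lambda^*(u)\oplus e$ with $u\in U$. Let $\beta$ be the latest $B_i'$, initially $-\infty$. Step 3 maintains two invariants.

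- **(I1)** $U=\{v:\lambda^*(v)<\beta\}$, and $\mathrm{val}=\lambda^*$ on $U$.
- **(I2)** All labels in $Q$ are candidates and are at least $\beta$. Every candidate below $B$ at an unmarked node is in $Q$.

Both hold initially. Suppose they hold before iteration $i$, and let $F$ be the set of candidates at unmarked nodes. For unmarked $v$, the label $\lambda^*(v)$ equals $\lambda_F(v)$ computed in $H_0-U$. To see this, follow last arcs back from $v$ until reaching a label of $S^*$ or a tail in $U$.

Labels increase along walks. So by (I2), the values of $\lambda_F$ below $B_i$ are exactly those of $\lambda_{S_i}$. By induction, $U_i$ consists of the previously unmarked nodes with $\lambda^*(v)<B_i'$, with their correct values.

We also have $B_i'>\beta$. For a full subcall, $B_i'=B_i$ exceeds a key that is at least $\beta$. For a partial subcall, $U_i$ is nonempty and its nodes have $\lambda^*\ge\beta$. So (I1) is restored. Every candidate below $B_i'$ is now at a marked node, so items 4–6 restore (I2).

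Each iteration marks a node or deletes a label, and new labels arise only from newly marked nodes. Hence the loop ends. If $Q$ is then empty, no candidate below $B$ is at an unmarked node, so $U=\{v:\lambda^*(v)<B\}$. Otherwise $|U|\ge K$ and $B'=\beta<B$. In both cases $U=\{v:\lambda^*(v)<B'\}$.

Now $\lambda_S$ is the minimum of $\lambda^*$ and the functions $\lambda_\sigma$ for retired $\sigma$. All values of the latter below $B$ were saved. So Step 4 produces the specified set and labels. Finally, by (1) and (2),
$$|U|\le K+2K/2^t+k|S|\le K+(2+L^2)K/2^t\le2K.\qquad∎$$

### 4.3 Running time

Say that local searches have *cost $c$* if each takes $O(c|R|)$ time, apart from set-up work of the following kind. A local search may do set-up work for $O(k)$ nodes, all with $\lambda_\sigma(v)<B$. The set-up work for any one node totals $O(\Delta t)$ over the run.

**Lemma 6.** If local searches have cost $c$, a run with budget $K_0$ takes $O(K_0(L/k+\Delta t))$ time.

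*Proof.* The recursion has at most $1+L/t$ levels. Calls on the same level return disjoint sets, and at most $2K_0$ nodes are marked. We can therefore afford:

- $O(c|U|)$ for every call;
- $O(\Delta t)$ for every marked node, and hence $O(t)$ for every arc with a marked tail.

We charge all work to these two accounts. The last arc nil of the initial source counts as one extra arc. A call with no sources takes $O(1)$ time, which we include in the iteration that made it.

*Size estimates.* Every call has $|S|\le|U|$. A full call marks all its source nodes, and a partial call has $|S|\le K\le|U|$. In a partial non-base call, (1) and (2) give the stronger bound
$$L^2t\,|S|\le KL^3t/2^t\le Kt/2^{t/2}=O(|U|).\tag{3}$$
Also $|\Phi|\le|U|$. In a full call all nodes of $\Phi$ lie in $U$, and in a partial call $|\Phi|\le k|S|\le K$.

*Spent arcs.* Say a label is *used* when it is a source of a call or belongs to a group being removed from $Q$.

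After a call returns $B'$, every label used later is at least $B'$. Indeed, by (I2) its caller continues only with labels at least $B'$ and their extensions. The caller also returns a bound at least $B'$, so the statement follows by induction up the recursion.

On the other hand, successive used labels with the same last arc $e=uv$ never increase. The group of $u$ is created in successive calls going up the recursion, each time after its previous group has been discarded, and $\mathrm{val}(u)$ never increases.

Consequently, once a label with last arc $e$ has been used and a call then returns a larger bound, no label with last arc $e$ is used again. We say that $e$ is *spent*.

*Base calls.* The heap has at most $(\Delta+1)K=2^{O(t)}$ entries, so the time is $O(1+\Delta t|U|)$. Base calls return disjoint sets, so we charge this to the marked nodes.

*Loading and set-up.* Charge this work to the node concerned if it is eventually marked. That covers all set-up work in full calls. The set-up work in a partial call is $O(k|S|\Delta t)=O(|U|)$ by (3).

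*Steps 1, 2 and 4.* A local search for a kept source adds at least $|R|/2$ nodes to $\Phi$. These searches and Step 2 take $O(c|\Phi|+|S|)=O(c|U|)$ time.

A retired source costs $O(ck)=O(t)$, including Step 4. In a partial call, (3) pays for this. In a full call, charge the source's last arc. The source is not passed to any subcall, and the arc is spent when the call returns. So each arc is charged in this way at most once.

*Step 3.* Suppose an iteration removes $j$ groups. If $Q$ is emptied, its heap operations take $O(j+|U_i|)$ time by (F1).

Otherwise $j=M$. Selection takes $O(M)$ time by (F2) and leaves at most $M+1$ subtrees. First meld the groups to be inserted, in $O(j+|U_i|)$ time. Then meld the result with those subtrees. There are at most $|S|+|U|\le3M2^{2t}$ groups, so this takes $O(Mt)$ time by (F1).

Forming new arc groups takes $O(c|U_i|)$ time. So, apart from $O(c|U_i|)$, the iteration costs $O(t)$ per removed group, plus $O(1)$ per label below $B_i$ in a removed arc group. Scanning a tour group is included, since $k\le t$. There are three cases to pay for.

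**(i) The subcall is partial.** The cost is $O(M(t+L))=O(K/2^t)=O(|U_i|)$.

**(ii) The subcall is full, and the group is an arc group.** Charge $O(t)$ to the last arc of each of its labels below $B_i$. There is at least one such label. These arcs are spent when the subcall returns, so each arc is charged in this way at most once.

**(iii) The subcall is full, and the group is a tour group.** The iteration deletes the group's key. So the current call has at most $|S|$ such removals, and (3) pays for them if the current call is partial.

Suppose the current call is full, and a particular tour group is removed in $a$ iterations with full subcalls. After each of them, the node of its old key is marked, while all its remaining labels are at unmarked nodes. The nodes of these $a$ keys therefore lie in $a$ different sets $U_i$.

The group's segment is a walk inside $U$ that visits all these nodes. So at least $a-1$ of its steps use an arc whose ends are both in $U$ but not in a common $U_i$. Charge all removals but the first to these steps.

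An arc has this property in at most one call, namely the lowest call whose output contains both its ends. It occurs at most twice in that call's tours. So it receives $O(t)$ in total. The first removals of all tour groups cost $O(t|\Phi|/k)=O(c|U|)$. ∎

**Corollary 7.** If $2N\le2^L$ and local searches have cost $c$, a prefix search takes $O(|Z|(L/k+\Delta kc))$ time.

*Proof.* Perform fresh runs with $B=\infty$ and $K=1,2,4,\dots$ until one is full or returns $\bot$. Discard any nodes with labels beyond that of $\bot$. If the last budget is $K>1$, the previous run returned at least $K/2$ nodes, all in $Z$. So the budgets sum to $O(|Z|)$, and Lemma 6 applies. ∎

## 5. Proof of Theorem 1

Put $L=\lceil\log N\rceil+1=\Theta(\log n)$. It remains to implement local searches and choose the parameters.

### Bound (b)

Take $\delta=\lceil m/n\rceil$ and $\Delta=\delta+2\le L$.

A local search runs Dijkstra's algorithm from $\sigma$ in $H_0$ with a Fibonacci heap, ignoring labels at least $B$. The tree $R$ joins each reached node by the arc that first reached it. Stop as soon as $R$ has $k$ nodes or meets $\Phi$. If the heap empties first, retire $\sigma$.

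Scan each settled node's arcs in sorted order, using a linked copy of its array, and stop at the first label at least $B$. When an arc to a marked node is met, unlink it for the rest of the run. Loading and unlinking count as set-up work.

The other scanned arcs with labels below $B$ lead to distinct nodes of $R$. There are thus at most $\min(k,\Delta)$ of them per settled node. Hence local searches have cost
$$c=\min(k,\Delta)+6\lceil\log L\rceil,$$
and (1) holds for every $k\le L$. Choose $k=\lceil\kappa\rceil$, where
$$\kappa=\min\Big\{\sqrt{L/(\Delta\log L)},\ \max\big\{\sqrt L/\Delta,\ (L/\Delta)^{1/3}\big\}\Big\}.$$

The hypothesis on $m$ gives $\kappa=\Omega(1)$, so $k=\Theta(\kappa)$. The definition gives $\Delta\kappa^2\log L\le L$ and $\Delta\kappa^2\min(\kappa,\Delta)\le L$. Therefore $\Delta kc=O(L/k)$. By Corollary 7, the cost of a prefix search per output node is
$$g=O(L/\kappa)=O\Big(\sqrt{\Delta L\log L}+\min\big\{\Delta\sqrt L,\ \Delta^{1/3}L^{2/3}\big\}\Big).$$

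Theorem 2 gives time $O(ng+m\log\log n)$. This is bound (b), because $m\log\log n\le\sqrt{mn\log n\log\log n}$ in the stated range.

### Bound (a)

Take $\delta=1$ and $\Delta=3$. Put $c=\lceil\sqrt{\log L}\,\rceil$ and $k=\lceil\sqrt{L/c}\,\rceil$. Then (1) holds and $t\ge\sqrt L$. We show that local searches can be given cost $c$. Corollary 7 then gives $g=O(\sqrt{Lc})=O(\sqrt L(\log L)^{1/4})$, and Theorem 2 gives (a).

We implement a local search by a second, *inner* copy of Search, with its own marks and scratch arrays. It works on the graph $H_0$ of the outer call, with parameters
$$L'=\lceil\log L\rceil+1,\qquad k'=\lceil\sqrt{L'}\,\rceil,\qquad c'=2.$$
These satisfy (1) for large $n$.

Perform inner runs from $\sigma$ with bound $B$ and budgets $1,2,4,\dots$. Stop when a run is full, returns a node of $\Phi$, or returns at least $k$ nodes. By selection, truncate its output at the first node of $\Phi$ or the $k$-th node in label order, whichever comes first. If neither exists, the run was full and $\sigma$ is retired. The last arcs of the remaining nodes form the required tree $R$.

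As in Corollary 7, the last budget is at most $2|R|\le2^{L'}$. By Lemma 6 the inner runs take $O(|R|\sqrt{L'})=O(c|R|)$ time, provided *their* local searches take $O(1)$ time per node.

To achieve this, build a table for a node $v$ the first time an inner local search starts at $v$. Keep it for the rest of the outer run. The table is a trie of all walks in $H$ that start at $v$ and have at most $k'$ arcs. Each walk is ranked by (length, number of arcs, end node, last arc), with ties broken arbitrarily. The ranking does not depend on marks. It agrees with the order of labels for any starting label at $v$.

There are at most $3^{k'+1}=2^{O(\sqrt{\log L})}$ such walks. The table therefore has size $o(\sqrt L)$ and takes $o(\sqrt L)=O(t)$ time to build.

Tables are needed only at nodes of inner sources. Each such node has $\lambda_\sigma<B$, and is either the node of $\sigma$ or an out-neighbor of a node marked by an inner run. So there are $O(k)$ of them per outer local search. Table construction thus qualifies as outer set-up work.

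An inner local search is now Dijkstra's algorithm with the stopping rule used for (b), and with its queue stored as a bit mask of walk ranks. It extracts the pending walk of least rank and skips it if its end node is already settled. Otherwise it settles that node. It then inserts those of the walk's at most three extensions that are below the current bound and end at nodes unmarked in both copies.

A settled walk has fewer than $k'$ arcs, so its extensions are in the trie. The mask has $o(\sqrt L)$ bits, so one lookup table of size $o(n)$ finds its least set bit in constant time. Each reached node therefore costs $O(1)$, as required. ∎

## 6. Remarks

Theorem 2 uses prefix search as a black box. Any faster prefix search gives a faster arborescence algorithm, down to $O(m\log\log n)$. We do not know whether an arbitrary SSSP algorithm can be used in its place. The improvements here are asymptotic, and we make no claim of practical speed.
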